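\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[utf8]{inputenc}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\one}{{\mathbf 1}}
\DeclareMathOperator{\diver}{div}
\def\mG{\mathsf{G}}
\def\mV{\mathsf{V}}
\def\mE{\mathsf{E}}
\def\cin{c_{\rm in}}
\def\cout{c_{\rm out}}

\title[Intersection tails and continuous symmetry breaking]{Intersection tails and continuous symmetry breaking on graphs of isoperimetric dimension larger than two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the XY model on an infinite graph of bounded degree is magnetized at low temperature whenever the graph satisfies a $d$-isoperimetric inequality for some $d>2$. No symmetry and no upper bound on the volume growth are assumed, and the threshold $2$ is optimal. The main step is to construct random paths with exponential intersection tails on every such graph. The paths are driven by currents that are dual to the energy of the discrete $1$-Laplacian. As a consequence, on quasi-transitive graphs both spontaneous magnetization and the existence of such paths are equivalent to transience.
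\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

The \emph{XY model}, or plane rotator, on a graph $\mG=(\mV,\mE)$ is given by the expectations
\begin{equation}\label{eq:xy}
\langle F\rangle_{\Lambda,\beta}:=\frac1Z\int F(\theta)\exp\Big(\beta\sum_{xy}\cos(\theta_x-\theta_y)\Big)\prod_{x\in\Lambda}d\theta_x,\qquad \beta>0\ .
\end{equation}
Here $\Lambda\subset\mV$ is finite, the angles $\theta_x$ vanish outside $\Lambda$, and the sum runs over the edges that meet $\Lambda$. It is the simplest spin system with a continuous symmetry. The basic question is whether the \emph{magnetization}
\[
{\rm mag}_\beta(x):=\inf_{\Lambda\ni x}\langle\cos\theta_x\rangle_{\Lambda,\beta}
\]
is positive for large $\beta$. If it is, then there are Gibbs measures that are not rotation invariant.

On $\Z^d$ this happens exactly for $d\ge3$. The positive half of this statement was proved in~\cite{FSS} by reflection positivity. The negative half, the Mermin--Wagner theorem, extends to recurrent graphs~\cite{Cas,MW}. Since the 1990s it has been an open problem to find a converse on general graphs. Transience alone is not sufficient, already on trees; see~\cite{PS} for a discussion. A proof on $\Z^d$ that uses no reflections was found by Garban and Spencer~\cite{GS}, building on~\cite{AMMSS}, and some random Euclidean graphs are treated in~\cite{DG}.

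For percolation, the existence of an ordered phase has by now been derived from isoperimetry alone~\cite{DGRSY,EST,HST}. This does not imply that a continuous symmetry is broken, as $\Z^2$ shows. Our aim is to prove the corresponding theorem for the XY model.

In what follows $\mG$ is infinite and connected, and its degrees are at most $\Delta<\infty$. We write $\partial A$ for the set of edges with exactly one endpoint in $A$. The \emph{$d$-isoperimetric inequality} reads
\begin{equation}\tag{$\rm IS_d$}\label{IS}
|A|^{\frac{d-1}{d}}\le C_d|\partial A|\qquad\hbox{for all finite }A\subset\mV\ .
\end{equation}
Our three results are the following.

\begin{itemize}
\item \textbf{Intersection tails.} Following Benjamini, Pemantle and Peres~\cite{BPP}, a probability measure on infinite simple paths from a fixed node has \emph{exponential intersection tails} if the number of edges shared by two independent samples has a finite exponential moment. Such measures are known on $\Z^d$ for $d\ge3$~\cite{BPP}, on certain wedges~\cite{HM} and on the Heisenberg group~\cite{BS}. They also exist on graphs containing a tree of branching number larger than one, such as Cayley graphs of exponential growth~\cite{Lyo}. Each of these constructions uses coordinates or a tree. We denote by $|\gamma\cap\gamma'|$ the number of common nodes of two paths, which bounds the number of their common edges.

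\begin{theo}\label{t:eit}
Let $\mG$ satisfy \eqref{IS} for some $d>2$. Then there is $\varepsilon=\varepsilon(\Delta,d,C_d)>0$ with the following property. For each $x\in\mV$ there is a probability measure $\Pi_x$ on infinite simple paths starting at $x$ such that
\[
\iint e^{\varepsilon|\gamma\cap\gamma'|}\,d\Pi_x(\gamma)\,d\Pi_x(\gamma')\le2\ .
\]
\end{theo}

\item \textbf{Symmetry breaking.} Combining these paths with the argument of~\cite{GS}, we obtain our main result.

\begin{theo}\label{t:xy}
Let $\mG$ satisfy \eqref{IS} for some $d>2$. Then there is $C=C(\Delta,d,C_d)$ such that
\[
{\rm mag}_\beta(x)\ge1-\frac C\beta\qquad\hbox{for all }x\in\mV\hbox{ and all }\beta\ge C\ .
\]
\end{theo}

Both theorems fail for $d=2$, on $\Z^2$. As far as we know, neither of them was previously available for any finite value of $d$.

\item \textbf{Quasi-transitive graphs.} If the automorphism group of $\mG$ has finitely many orbits, we obtain a complete classification. It includes all Cayley graphs of groups of intermediate growth.

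\begin{theo}\label{t:trans}
For a quasi-transitive graph $\mG$ the following are equivalent.
\begin{enumerate}[(a)]
\item Simple random walk on $\mG$ is transient.
\item $\mG$ admits a measure on paths with exponential intersection tails.
\item ${\rm mag}_\beta(x)>0$ for some $\beta<\infty$ and some $x\in\mV$.
\end{enumerate}
\end{theo}
\end{itemize}

Our starting point is the work of Hua and Mugnolo~\cite{HuaMug} on the parabolic $p$-Laplace equation. They apply the $\ell^1$ form of \eqref{IS} to powers of a function, and insert the resulting Sobolev inequality in an energy estimate for truncations. For small $p$, their estimate shows that the solution starting from $\one_A$ vanishes by a time $T$ of order $|A|^{p/d}$, with a constant that stays bounded as $p\to1$.

Heuristically, two paths that spread over a volume $v$ in time $T=v^{p/d}$ meet about $T^2/v$ times on that scale, and this is small if $d>2p$. Thus simple random walk, for which $p=2$, cannot go below dimension four, whereas $p=1$ predicts the correct threshold. The difficulty is that a nonlinear semigroup does not move individual particles. We therefore use a minimax argument to build a mixture of Markov chains that is almost as fast as the evolution with $p=1$, on all sets at once. The two devices of~\cite{HuaMug}, powers and truncations, enter in Lemmas~\ref{l:nash}, \ref{l:metric} and~\ref{l:decay}. A second difficulty is that paths with dense clumps have heavier than exponential intersection tails. We remove the clumps scale by scale.

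Several other ideas are borrowed. Answering cuts by single-commodity flows is the idea of~\cite{KRV}. Lemma~\ref{l:metric} is a variant of the spreading metric inequalities of~\cite{ENRS}, and its proof uses the Mazur map in the spirit of~\cite{Mat}. The random sets in Lemma~\ref{l:lip} are those of Bourgain~\cite{Bou}, and Lemma~\ref{l:decay} is an argument of Nash type~\cite{Nash}.

Section~\ref{sec:2} contains the functional inequalities. In Section~\ref{sec:3} we carry out one step of the construction, and in Section~\ref{sec:4} we iterate it. The three theorems are proved in Section~\ref{sec:5}.

\section{General setting and the total variation functional}\label{sec:2}

We will replace the edges of $\mG$ by longer and longer walks, keeping the node set fixed.

\begin{defi}
A \emph{network} on $\mV$ is a set of \emph{arcs} $e$. Each arc has a tail $e_-\in\mV$, a head $e_+\in\mV$ and a weight $\mu(e)>0$. There is an involution $e\mapsto\bar e$ that exchanges tail and head and preserves $\mu$. We require that each node is the tail of finitely many arcs and that
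\[
\nu(x):=\sum_{e_-=x}\mu(e)\in[\tfrac12,1]\ .
\]
For $e_-=x$ we set $q_x(e):=\mu(e)/\nu(x)$, and we let $Q(x,y):=q_x\{e:e_+=y\}$.
\end{defi}

The rows of $Q$ sum to $1$ and its columns to at most $2$. We write $\nabla f(e):=f(e_+)-f(e_-)$ and $\mu(\partial A):=\frac12\sum_e\mu(e)|\nabla\one_A(e)|$. The network \emph{expands at rate $\varphi$ up to volume $s$} if $\mu(\partial A)\ge\varphi|A|$ whenever $|A|\le s$. In this case, integration over level sets gives
\begin{equation}\label{eq:coarea}
2\varphi\sum_xf(x)\le\sum_e\mu(e)|\nabla f(e)|\qquad\hbox{if }f\ge0\hbox{ and }|\{f>0\}|\le s\ .
\end{equation}
In this section and the next, $c_0$ and $C$ denote positive absolute constants that may change from line to line.

\begin{lemma}\label{l:nash}
Let the network expand at rate $\varphi$ up to volume $s$. If $f\ge0$ and $\sum_x f(x)\le b$, then
\[
\sum_e\mu(e)|\nabla f(e)|^2\ge\varphi^2\Big(\sum_xf(x)^2-\frac{2b^2}s\Big)\ .
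\]
\end{lemma}

\begin{proof}
The truncation $h:=(f-b/s)_+$ is supported on at most $s$ nodes. By \eqref{eq:coarea} for $h^2$ and the Cauchy--Schwarz inequality,
\[
2\varphi\sum h^2\le2\Big(\sum\mu|\nabla h|^2\Big)^{1/2}\Big(\sum h^2\Big)^{1/2}\ .
\]
It remains to use $|\nabla h|\le|\nabla f|$ and $f^2\le h^2+2bf/s$.
\end{proof}

In the next two lemmas $v\ge1$ is a power of two, $\alpha:=\log_2(8v)$, and the network expands at rate $\varphi$ up to volume $4v$.

\begin{lemma}\label{l:metric}
Let $\rho$ be a pseudometric on $\mV$ that vanishes on pairs of nodes outside some finite set. Let $p,w\ge0$ be finitely supported functions. Assume that for each $x$ the inequality
\begin{equation}\label{eq:spread}
\rho(x,y)+p(x)+p(y)\ge w(x)
\end{equation}
fails for at most $2v$ nodes $y$. Then
\[
\sum_xw(x)\le6\sum_xp(x)+\frac{16\alpha}\varphi\sum_e\mu(e)\rho(e_-,e_+)\ .
\]
\end{lemma}

\begin{proof}
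Let $r(x)$ be the largest $r\ge0$ such that the open $\rho$-ball of radius $r$ around $x$ has at most $4v$ nodes. The function $r$ is finitely supported and $1$-Lipschitz with respect to $\rho$. Put $g_y(x):=(r(y)-2\rho(x,y))_+$. If $g_y(x)>0$, then $\rho(x,y)<\min\{r(x),r(y)\}$. Hence each function $g_y$ and each vector $g(x):=(g_y(x))_{y}$ has at most $4v$ nonzero entries. Therefore
\[
\|g(x)\|_\alpha\ge r(x),\qquad\|g(x)-g(x')\|_\alpha\le2(8v)^{1/\alpha}\rho(x,x')=4\rho(x,x')\ .
\]
Set $f_y(x):=g_y(x)^\alpha\|g(x)\|_\alpha^{1-\alpha}$, with value $0$ if $g(x)=0$. Differentiation and Hölder's inequality show that $g\mapsto g^\alpha\|g\|_\alpha^{1-\alpha}$ is $2\alpha$-Lipschitz from the positive cone of $\ell^\alpha$ to $\ell^1$. Applying \eqref{eq:coarea} to each $f_y$ and summing over $y$, we get
\[
2\varphi\sum_xr(x)\le8\alpha\sum_e\mu(e)\rho(e_-,e_+)\ .
\]

The nodes with $w\le4p$ or $w\le4r$ contribute at most $4\sum p+4\sum r$ to $\sum w$. Let $X$ be the set of the remaining nodes. For $x\in X$ the open ball of radius $w(x)/4$ has more than $4v$ nodes. We choose in it a set $Y_x$ of $2v$ nodes that satisfy \eqref{eq:spread}, so that $p\ge w(x)/2$ on $Y_x$.

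Fix $y$, and among all $x\in X$ with $y\in Y_x$ let $x^*$ maximize $w$. Each such $x$ satisfies $\rho(x^*,x)+p(x^*)+p(x)<w(x^*)$, so there are at most $2v$ of them. We conclude that
\[
\sum_{x\in X}w(x)\le\frac1v\sum_{x\in X}\sum_{y\in Y_x}p(y)\le2\sum_yp(y)\ .\qedhere
\]
\end{proof}

For $m>0$ and finitely supported $u$ we consider the following regularization of the energy of the $1$-Laplacian:
\begin{equation}\label{eq:K}
K_m(u):=\inf_h\Big(m\sum_e\mu(e)|\nabla h(e)|+\sum_x\nu(x)|u(x)-h(x)|\Big)\ .
\end{equation}
The infimum is taken over finitely supported $h$.

\begin{lemma}\label{l:lip}
Let $z_A\ge0$ be weights on finitely many sets $A$ with $|A|\le v$, and let $D(x,y):=\sum_Az_A|\one_A(x)-\one_A(y)|$. Then there is a finitely supported function $u$, $1$-Lipschitz with respect to $D$, such that
\[
K_m(u)\ge c_0\alpha^{-2}\min\{1,m\varphi\}\sum_Az_A|A|\ .
\]
\end{lemma}

\begin{proof}
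The function $z(x):=\sum_{A\ni x}z_A$ is $1$-Lipschitz. If $D(x,y)\le z(x)/2$, then $\sum_{A\ni x,y}z_A\ge z(x)/2$. For $z(x)>0$ this can hold for at most $2v$ nodes $y$.

Let $u_y(x):=(z(y)/5-D(x,y))_+$. If $u_y(x)>0$, then $D(x,y)<z(x)/4$ and $z(y)\le5z(x)/4$. If in addition $u_y(x')>0$, then $D(x,x')<z(x)/2$.

Choose $i$ uniformly in $\{1,\dots,\alpha\}$, put each node in a set $S$ independently with probability $2^{-i}$, and let $u:=\max(\{0\}\cup\{u_y:y\in S\})$. This random function is $1$-Lipschitz and finitely supported, and it has finitely many possible values.

Suppose that $D(x,x')>z(x)/2>0$. Given $i$, the variables $u(x)$ and $u(x')$ are independent. For $0\le s<z(x)/5$, the number $n$ of nodes $y$ with $u_y(x)>s$ lies in $[1,2v]$. Hence $\frac14\le n2^{-i}\le\frac12$ for some $i\le\alpha$, and for this $i$ the event $\{u(x)>s\}$ has probability in $[\frac15,\frac12]$. By independence, exactly one of $u(x),u(x')$ then exceeds $s$ with probability at least $\frac15$. Integrating over $s$ we find
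\[
\E|u(x)-u(x')|\ge\frac{z(x)}{25\alpha}=:w(x)\ .
\]

For each value of $u$ choose $h$ that attains \eqref{eq:K} up to an error $\delta>0$. Then $\rho(x,y):=\E|h(x)-h(y)|$ and $p:=\E|u-h|$ satisfy the assumptions of Lemma~\ref{l:metric}. Thus
\[
\E K_m(u)+\delta\ge m\sum_e\mu(e)\rho(e_-,e_+)+\frac12\sum_xp(x)\ge\min\Big\{\frac{m\varphi}{16\alpha},\frac1{12}\Big\}\sum_xw(x)\ .
\]
Since $\sum_xz(x)=\sum_Az_A|A|$ and $\delta$ is arbitrary, some value of $u$ is as required.
\end{proof}

\section{Markov chains driven by currents}\label{sec:3}

In this section we fix a network, an integer $t$ larger than an absolute constant, and an integer $M\ge t^{23}$. Some of the pairs $(e,f)$ with $e_+=f_-$ are declared \emph{compatible}. We assume that this relation is invariant under $(e,f)\mapsto(\bar f,\bar e)$ and that
\begin{equation}\label{eq:comp}
q_{e_+}\{f:(e,f)\hbox{ is not compatible}\}\le\tfrac1{20}\qquad\hbox{for every arc }e\ .
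\end{equation}

\subsection{Words and labels}

A \emph{word} is a sequence $\omega=(e_1,\dots,e_n)$ of arcs, called its \emph{letters}, in which $e_i$ leads from a node $x_{i-1}$ to a node $x_i$. Its tail is $\omega_-:=x_0$, its head is $\omega_+:=x_n$, and its reversal is $(\bar e_n,\dots,\bar e_1)$.

A random word with a given tail is \emph{tame} if the following holds for all $i$: conditionally on $e_1,\dots,e_{i-1}$ and on the existence of $e_i$, the law of $e_i$ is at most $2q_{x_{i-1}}$. Tameness is preserved under mixtures and under concatenation.

A \emph{current} is a function $J$ on arcs such that
\[
J(\bar e)=-J(e),\qquad|J(e)|\le t^{-2}\mu(e),\qquad|\diver J(x)|\le\frac{\nu(x)}{2M}\ ,
\]
where $\diver J(x):=\sum_{e_-=x}J(e)$. Put $c:=\mu+J$. The arcs that enter $x$ and the arcs that leave $x$ have total $c$-weights
\[
\cin(x)=\nu(x)-\diver J(x),\qquad\cout(x)=\nu(x)+\diver J(x)\ .
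\]
Normalizing $c$ on these two sets gives probability measures $\pi_x^{\rm in}$ and $\pi_x^{\rm out}$. Both $\pi_x^{\rm out}$ and the reversal of $\pi_x^{\rm in}$ are at most $(1+2t^{-2})q_x$.

\begin{defi}
A \emph{label} $\lambda$ consists of a current $J$ and, for each $x$, a coupling $\pi_x$ of $\pi_x^{\rm in}$ and $\pi_x^{\rm out}$ that is supported on compatible pairs and satisfies $\pi_x\le\frac54\,\pi_x^{\rm in}\otimes\pi_x^{\rm out}$.
\end{defi}

\begin{lemma}\label{l:label}
Every current belongs to some label.
\end{lemma}

\begin{proof}
Let $S$ and $S'$ be sets of arcs entering and leaving $x$, with probabilities $b$ and $b'$. By the max-flow min-cut theorem, it suffices to show that the compatible pairs in $S\times S'$ have product measure at least $\frac45(b+b'-1)$. By symmetry we may assume $b'\ge b$, and there is nothing to prove unless $b'\ge\frac12$. By \eqref{eq:comp} the measure in question is at least $b(b'-\frac1{10})\ge\frac45bb'\ge\frac45(b+b'-1)$.
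\end{proof}

Let $\tau:=(1-1/M)\nu$. Each label defines a Markov chain on arcs. After an arc $e$ with head $x$, the chain stops with probability $1-\tau(x)/\cin(x)$. Otherwise it draws the next arc from $\pi_x(\cdot\mid e)$. The stopping probability always lies in $[\frac1{3M},\frac2M]$.

From each node $x$ we start this chain with first letter distributed as $\pi_x^{\rm out}$ and with total mass
\begin{equation}\label{eq:start}
M(\cout(x)-\tau(x))=\nu(x)+M\diver J(x)\ .
\end{equation}
The words produced are tame. Their measure is
\[
W_\lambda(\omega)=M\Big(1-\frac{\tau}{\cout}\Big)(x_0)\,\Big(1-\frac\tau{\cin}\Big)(x_n)\prod_{i=1}^nc(e_i)\prod_{i=1}^{n-1}\frac{\tau(x_i)\pi_{x_i}(e_i,e_{i+1})}{c(e_i)c(e_{i+1})}\ .
\]
Two facts can be read off this formula. First, the reversal of $W_\lambda$ is $W_{\bar\lambda}$, where $\bar\lambda$ consists of $-J$ and the reversed couplings. Second, we have the following description.
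\begin{enumerate}[(W)]
\item The words with one marked occurrence of a given arc $e$ have total mass $Mc(e)$. After normalization, the letters that follow the mark are generated by the chain of $\lambda$ started from $e$. Independently, the reversed letters that precede it are generated by the chain of $\bar\lambda$ started from $\bar e$.
\end{enumerate}
We write $W_\lambda(\partial A):=\frac12\sum_\omega W_\lambda(\omega)|\one_A(\omega_+)-\one_A(\omega_-)|$.

\subsection{Acceleration}

\begin{lemma}\label{l:accel}
\begin{enumerate}[(1)]
\item If $\lambda$ has zero current, then $W_\lambda(\partial A)\ge\frac14\mu(\partial A)$ for all finite $A$.
\item Let $v$ be a power of two, and let the network expand at rate $\varphi$ up to volume $4v$. Then there is a random label $\lambda$ such that
\[
\E\,W_\lambda(\partial A)\ge\frac{c_0}{\log^2(8v)}\min\{1,Mt^{-2}\varphi\}\,|A|\qquad\hbox{whenever }|A|\le v\ .
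\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Here the stopping probability is $1/M$, and the unstopped chain preserves $\mu$. Let $D_n$ be the mass, for this stationary chain, of the event $\one_A(x_0)\ne\one_A(x_n)$. Then $2\mu(\partial A)=D_1\le D_n+D_{n+1}$. Consequently
\[
2W_\lambda(\partial A)=\sum_{n\ge1}\frac1M\Big(1-\frac1M\Big)^{n-1}D_n\ge\frac12\Big(1-\frac1M\Big)D_1\ge\frac{D_1}4\ .
\]

(2) The labels form a compact metrizable space under pointwise convergence. The map $\lambda\mapsto W_\lambda(\partial A)$ is continuous, since word lengths have uniformly geometric tails. By weak compactness it suffices to treat finitely many sets $A$. By the minimax theorem it then suffices, for given weights $z_A\ge0$, to find one label that satisfies the weighted sum of the desired inequalities.

Take $D$ and $u$ from Lemma~\ref{l:lip}, with $m:=Mt^{-2}$. By the Hahn--Banach theorem there is a linear functional $\Phi$ on finitely supported functions with $|\Phi|\le K_m$ and $\Phi(u)=K_m(u)$. Since $|\Phi(h)|\le m\sum\mu|\nabla h|$, a second application gives
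\[
\Phi(h)=M\sum_eJ(e)\nabla h(e)
\]
with $J$ antisymmetric and $|J|\le t^{-2}\mu$. Moreover $2M|\diver J(x)|=|\Phi(\one_{\{x\}})|\le\nu(x)$. So $J$ is a current, and by Lemma~\ref{l:label} it belongs to a label $\lambda$. Telescoping along words and using (W), we obtain
\[
2\sum_Az_AW_\lambda(\partial A)\ge\sum_\omega W_\lambda(\omega)\big(u(\omega_+)-u(\omega_-)\big)=M\sum_ec(e)\nabla u(e)=K_m(u)\ ,
\]
because $\sum_e\mu(e)\nabla u(e)=0$. Lemma~\ref{l:lip} completes the proof.
\end{proof}

\subsection{Decay}

\begin{lemma}\label{l:decay}
Let the network expand at rate $t^{-4}$ up to volume $s$, where $0<s\le\exp(t^{3/2})$. Fix a label, a first letter and a node $y$. For $n\ge t^{11}$, the probability that the $n$-th letter exists and has head $y$ is at most $C/s$.
\end{lemma}

\begin{proof}
Let $T$ be the operator that advances densities with respect to $c$ by one step of the chain. Norms of functions on arcs are taken with respect to $c$. The operator $T$ contracts $\ell^1$, and $\|T\|_{1\to\infty}\le5$ by tameness.

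Let $f\ge0$ be bounded with $\|f\|_1\le1$. Let $F(x)$ be the mean of $f$ under $\pi_x^{\rm in}$, and put $U:=\sum_ec(e)(f(e)-F(e_+))^2$. Define $F'$ and $U'$ in the same way from $Tf$. For an arc $e'$ leaving $x$,
\[
Tf(e')=\frac{\tau(x)}{\cout(x)}\big(F(x)+\xi(e')\big),\qquad\xi(e'):=\sum_e\pi_x(e\mid e')\big(f(e)-F(x)\big)\ .
\]
The function $\xi$ is centered under $\pi_x^{\rm out}$. The measure $5\pi_x^{\rm in}\otimes\pi_x^{\rm out}-4\pi_x$ is again a coupling, and under it the conditional mean of $f-F(x)$ is $-4\xi$. Hence the variance of $\xi$ is at most $\frac1{16}$ of the variance of $f$ under $\pi_x^{\rm in}$. Since $\tau\le\min\{\cin,\cout\}$, it follows that
\[
\|Tf\|_2^2\le\|f\|_2^2-\tfrac12U,\qquad\sum_ec(e)\big(Tf(e)-F(e_-)\big)^2\le C\big(U+M^{-2}\|f\|_2^2\big)\ .
\]
The second estimate gives
\[
\sum_e\mu(e)\big(F'(e_+)-F(e_-)\big)^2\le C\big(U+U'+M^{-2}\|f\|_2^2\big)\ .
\]
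As $\mu$ is symmetric, this also holds with $e_+$ and $e_-$ exchanged. So $\sum\mu|\nabla(F+F')|^2$ obeys a bound of the same form.

We have $\sum(F+F')\le6$ and $\sum F^2\ge\frac12(\|f\|_2^2-U)$. Lemma~\ref{l:nash}, applied to $F+F'$, therefore yields $U+U'\ge c_0t^{-8}\|f\|_2^2-Ct^{-8}/s$. Thus
\[
\|T^2f\|_2^2\le(1-c_0t^{-8})\|f\|_2^2+Ct^{-8}/s\ .
\]
Iterating, we find $\|T^j\|_{1\to2}^2\le C/s$ for $j=2t^{10}+1$. Up to reversal of arcs, the adjoint of $T$ is the corresponding operator for $\bar\lambda$. Hence $\|T^{2j}\|_{1\to\infty}\le C/s$, and the claim follows because $n-1\ge2j$.
\end{proof}

\section{A hierarchy of networks}\label{sec:4}

\subsection{Scales}

From now on $\mG$ satisfies \eqref{IS} with $d>2$. We fix $\kappa$, $\eta\in(0,1)$ and integers $a\ge23$ and $N$, all depending only on $d$, such that
\[
2+\eta<\frac1\kappa<d,\qquad\frac{a-7}\kappa>(2+\eta)(a+1),\qquad9(N-1)\ge\frac{30}\eta+2\ .
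\]
The constants $c_0$ and $C$ may now depend on $\Delta,d,C_d$, but on nothing else. We choose a large integer $L$ and, after it, a large integer $k_0$. For $k\ge0$ set
\begin{gather*}
t_k:=L+k,\qquad M_k:=t_k^a,\qquad R_k:=t_0t_1\cdots t_{k-1}\ ,\\
\ell_k:=R_k^{a+1},\qquad m_k:=\frac{R_k^{a-7}}{(\Delta+1)C_d},\qquad\sigma_k:=\ell_k^{-\eta/10}\ .
\end{gather*}
Since $R_k\ge k!$, any expression $C^kt_k^C$ is eventually smaller than any fixed positive power of $\ell_k$. We use this repeatedly for $k\ge k_0$.

We will construct networks of \emph{levels} $k=0,1,\dots$, whose data are denoted by $\mu_k,\nu_k,q_x^k,Q_k$. The arcs of level $0$ are the oriented edges of $\mG$, with weight $1/(\Delta+1)$, together with one loop at each node, weighted so that $\nu_0\equiv1$. The arcs of level $k+1$ will be words of at most $t_kM_k$ arcs of level $k$. So an arc of level $k$ splits into \emph{subarcs} of each level $j\le k$, and it traces a walk of at most $\ell_k$ steps in $\mG$.

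We define the occupation function $\chi_e$ by $\chi_e:=\frac12(\one_{\{e_-\}}+\one_{\{e_+\}})$ at level $0$, and additively for words. Thus $\|\chi_e\|_1\le\ell_k$ at level $k$.

Each level comes with a kernel $g_k\ge0$ on $\mV\times\mV$, beginning with $g_0(x,\cdot):=\sum_eq_x^0(e)\chi_e$. We maintain the following properties, which hold for $k=0$.
\begin{enumerate}[(H1)]
\item We have $\prod_{j<k}(1-t_j^{-2})\le\nu_k\le1$, and for all finite nonempty $A$
\[
\mu_k(\partial A)\ge\min\{t_k^{-4},m_k|A|^{-\kappa}\}|A|,\qquad\mu_k(\partial A)\ge16^{-k}m_0|A|^{1-1/d}\ .
\]
\item If $k\ge k_0$, then all entries of $Q_k$ are at most $\ell_k^{-2-\eta}$.
\item The row and column sums of $g_k$ are at most $\ell_k$, and $\sum_eq_x^k(e)\chi_e\le g_k(x,\cdot)$. If $k>k_0$, then $g_k\le4g_{k-1}+24M_{k-1}\ell_{k-1}^{-1-\eta}$ entrywise.
\item If $k\ge1$, then every arc of level $k$ is a good word whose consecutive letters are compatible, in the sense defined below. Moreover $q_x^k\le(1-t_{k-1}^{-2})^{-1}P_x^{k-1}$. Here $P_x^{k-1}$ is the law of a tame word whose first letter has law at most $(1+2t_{k-1}^{-2})q_x^{k-1}$.
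\end{enumerate}
For large $L$ the product in (H1) is at least $\frac12$. Also, iterating (H4) shows that under $q_x^k$ the first subarc of any level $j\le k$ has law at most $2q_x^j$.

\subsection{Compatible arcs and good words}

Assume that the levels up to $k$ have been built. For $k_0\le j\le k$ let $G_j:=Q_jg_j$. The entries of $G_j$ are at most $\ell_j^{-1-\eta}$, its row sums are at most $\ell_j$, and its column sums are at most $2\ell_j$. For $j\le k+1$ and $f,h\ge0$ define
\[
H_j:=\sum_{i\ge k_0:\ \ell_i\sigma_j\le1}G_i,\qquad I_j(f,h):=\sum_xH_jf(x)\,H_jh(x)\ .
\]
Only indices $i<j$ occur in $H_j$. In particular $I_{k_0}=0$. The bounds on the row and column sums give
\begin{equation}\label{eq:I}
I_j(f,h)\le8\sigma_j^{-2}\|f\|_1\|h\|_\infty\ .
\end{equation}
For a tame word with letters of level $j\in[k_0,k]$, (H2) and (H3) give the pointwise bounds
\begin{equation}\label{eq:tame}
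\begin{split}
\E[\chi_{e_i}\mid e_1,\dots,e_{i-1}]&\le2g_j(x_{i-1},\cdot)\ ,\\
\E[g_j(x_i,\cdot)\mid e_1,\dots,e_{i-1}]&\le2\ell_j^{-1-\eta}\ .
\end{split}
\end{equation}
In such expectations, terms that refer to a nonexistent letter or node are read as zero.

\begin{defi}
Two arcs $e,f$ of level $k$ with $e_+=f_-$ are \emph{compatible} if the following holds for each $j$ with $k_0\le j<k$. Let $\omega$ be the last subarc of $e$ of level $j+1$, and $\omega'$ the first subarc of $f$ of that level. Then $I_j(\chi_b,\chi_{b'})\le\sigma_j^2$ for all letters $b$ of $\omega$ and $b'$ of $\omega'$, except possibly when $b$ is the last letter and $b'$ the first.
\end{defi}

\begin{defi}\label{d:good}
A word $(e_1,\dots,e_n)$ in arcs of level $k$, with nodes $x_0,\dots,x_n$, is \emph{good} if $t_k^{11}\le n\le t_kM_k$ and, in case $k\ge k_0$, the following hold.
\begin{enumerate}[(a)]
\item $I_k(\chi_{e_i},\chi_{e_{i'}})\le\sigma_k^2$ whenever $|i-i'|\ge2$.
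\item $I_k(\chi_{e_i},g_k(x_{i'},\cdot))\le\sigma_k^4$ whenever $i'\notin\{i-1,i\}$.
\item $I_{k+1}(g_k(x_i,\cdot),g_k(x_{i'},\cdot))\le\sigma_k^6$ whenever $|i-i'|\ge2$.
\item For each $j\in[k_0,k]$ and $x\in\mV$, at most $4N$ indices $i$ satisfy $G_j\chi_{e_i}(x)>\sigma_j$.
\end{enumerate}
\end{defi}

Both notions are invariant under reversal.

\begin{lemma}\label{l:comp}
Compatibility at level $k$ satisfies \eqref{eq:comp}.
\end{lemma}

\begin{proof}
Fix $e$, put $x:=e_+$, and draw $f$ from $q_x^k$. Fix $j$ and let $\omega,\omega'$ be as in the definition.

The first letter $b'$ of $\omega'$ has law at most $2q_x^j$, so $\E\chi_{b'}\le2g_j(x,\cdot)$. Since $\omega$ is good, condition (b) gives $\E I_j(\chi_b,\chi_{b'})\le2\sigma_j^4$ for each letter $b$ of $\omega$ other than the last.

The law of $\omega'$ is at most $4P_x^j$. By \eqref{eq:tame}, each later letter $b'$ of $\omega'$ satisfies $\E\chi_{b'}\le16\ell_j^{-1-\eta}$. By \eqref{eq:I} it follows that $\E I_j(\chi_b,\chi_{b'})\le C\sigma_j^8$ for every $b$.

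By Markov's inequality, $(e,f)$ is incompatible with probability at most $\sum_{j\ge k_0}t_j^C\sigma_j^2\le\frac1{20}$.
\end{proof}

Section~\ref{sec:3} thus applies to level $k$, with $t:=t_k$ and $M:=M_k$.

\begin{lemma}\label{l:good}
Fix a label and an arc $e$ of level $k$. The word with a marked occurrence of $e$ described in {\rm(W)} fails to be good with probability at most $1/(32M)$. The word generated from the first letter $e$ fails to be good with probability at most $t^{-2}$.
\end{lemma}

\begin{proof}
The length condition fails with probability at most $(2t^{11}/M)^2+2e^{-c_0t}$ in the first case, and at most $2t^{11}/M+e^{-c_0t}$ in the second. For large $L$ these are at most half of the asserted bounds. So we may assume $k\ge k_0$. We write $\sigma:=\sigma_k$.

In the first case, number the letters so that $e_0=e$ leads from $x_{-1}$ to $x_0$. We show that with probability at least $1-t^C\sigma^2$, conditions (a)--(d) hold among all letters and nodes with indices in $[-tM,tM]$. This proves both assertions, since the word of the second case is the part with letters $e_0,e_1,\dots$

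Abbreviate $h_i:=g_k(x_i,\cdot)$. The bounds \eqref{eq:tame} hold for $i\ge1$ conditionally on all letters to the left of $e_i$. Their mirror images hold on the other side of $e_0$. For the marked letter itself we have
\begin{equation}\label{eq:ends}
I_k(h_{-1},h_0)\le t^C\sigma^6\ .
\end{equation}
Indeed, this is trivial for $k=k_0$. For $k>k_0$, apply the last inequality of (H3) to the two arguments in turn and use \eqref{eq:I}. This gives the bound $16I_k(g_{k-1}(e_-,\cdot),g_{k-1}(e_+,\cdot))+t^C\sigma^8$, and (c) for the good word $e$ yields \eqref{eq:ends}.

\emph{Two nodes.} Let $i<i'$ and $(i,i')\ne(-1,0)$. Then $i'\ge1$ or $i\le-2$. The second bound in \eqref{eq:tame}, or its mirror image, and \eqref{eq:I} show that $I_k(h_i,h_{i'})$ and $I_{k+1}(h_i,h_{i'})$ have mean at most $t^C\sigma^8$. Together with \eqref{eq:ends}, this gives $\E I_k(h_i,h_{i'})\le t^C\sigma^6$ for all $i\ne i'$.

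\emph{A letter and a node.} Consider $I_k(\chi_{e_i},h_{i'})$, where by symmetry $i'\ge i+1$. If $i'\ge1$, its mean is at most $t^C\sigma^8$ as before. Otherwise $i\le-1$, and the conditional mean of $\chi_{e_i}$ given the letters to its right is at most $2h_i$. In both cases the mean is at most $t^C\sigma^6$.

\emph{Two letters.} Let $i'\ge i+2$, where by symmetry $i'\ge1$. The first bound in \eqref{eq:tame} gives
\[
\E I_k(\chi_{e_i},\chi_{e_{i'}})\le2\,\E I_k(\chi_{e_i},h_{i'-1})\le t^C\sigma^6\ .
\]
By Markov's inequality and a union bound, (a), (b) and (c) fail with probability at most $t^C\sigma^2$.

Suppose now that (d) fails for some $j$ and $x$. Then $N$ of the offending indices are all nonnegative or all nonpositive, and differ pairwise by at least $2$. Fix $j$ and such indices, say $0\le i_1<\dots<i_N$. Given $e_{i_1}$, the number of possible nodes $x$ is at most
\[
\|G_j\chi_{e_{i_1}}\|_1/\sigma_j\le2\ell_k^3=2\sigma^{-30/\eta}\ .
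\]
For each such $x$ and each further index $i$, the mean of $G_j\chi_{e_i}(x)$ given the letters up to $e_{i-2}$ is at most $4\ell_j\ell_k^{-1-\eta}\le4\sigma^{10}$, by \eqref{eq:tame}. So $i$ is offending with conditional probability at most $4\sigma^9$. Altogether (d) fails with probability at most $t^C\sigma^{9(N-1)-30/\eta}\le t^C\sigma^2$.
\end{proof}

\subsection{The induction step}

\begin{lemma}\label{l:induction}
There are networks of all levels that satisfy {\rm(H1)--(H4)}.
\end{lemma}

\begin{proof}
We construct level $k+1$. Let $V$ be the smallest power of two with $V^{\kappa-1/d}\ge R_{k+1}^a$, so that $\log V\le Ct\log t$. We choose a label at random as follows. With probability $\frac12$ it is a fixed label with zero current. Otherwise we pick a power of two $v\le V$ uniformly, and use the random label of Lemma~\ref{l:accel}(2) with $\varphi=\min\{t^{-4},m_k(4v)^{-\kappa}\}$. Finally we reverse the label with probability $\frac12$.

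The measure $W:=\E W_\lambda$ is invariant under reversal. By \eqref{eq:start}, the words with tail $x$ have $W$-mass exactly $\nu_k(x)$. Let $P_x^k$ be their normalized law. The arcs of level $k+1$ are the good words of positive $W$-mass, and $\mu_{k+1}$ is the restriction of $W$ to them. By Lemma~\ref{l:good} we have $(1-t^{-2})\nu_k\le\nu_{k+1}\le\nu_k$, and (H4) follows.

\emph{Proof of} (H1). A word with exactly one end in $A$ contains a letter with exactly one end in $A$. By (W) and Lemma~\ref{l:good}, the discarded words contribute at most $\mu_k(\partial A)/16$ to $W(\partial A)$. On the other hand, $W(\partial A)\ge\mu_k(\partial A)/8$ by Lemma~\ref{l:accel}(1). Hence
\[
\mu_{k+1}(\partial A)\ge\tfrac12W(\partial A)\ge\tfrac1{16}\mu_k(\partial A)\ .
\]
This proves the second isoperimetric bound in (H1). By the choice of $V$, it also proves the first one when $|A|>V$. If $|A|\le V$, we use the power of two $v\in[|A|,2|A|)$. For large $L$ we obtain
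\[
\frac{\mu_{k+1}(\partial A)}{|A|}\ge\frac{c_0}{\log^3(8V)}\min\big\{1,t^{a-2}m_k(8|A|)^{-\kappa}\big\}\ge\min\big\{t^{-4},m_{k+1}|A|^{-\kappa}\big\}\ .
\]

\emph{Proof of} (H2). Level $k$ expands at rate $t^{-4}$ up to volume $s:=m_k^{1/\kappa}$, and $\log s\le Ct\log t\le t^{3/2}$. Summing the bound of Lemma~\ref{l:decay} over the possible lengths of good words, we get
\[
Q_{k+1}(x,y)\le CtM/s\le t^CR_{k+1}^{-(a-7)/\kappa}\ .
\]
By the choice of $a$, this is at most $\ell_{k+1}^{-2-\eta}$ if $k+1\ge k_0$.

\emph{Proof of} (H3). Let $\Gamma_k(x,y)$ be the mean number of letters with tail $y$ under $P_x^k$, and define
\[
g_{k+1}:=4\Gamma_kg_k\ .
\]
The row sums of $\Gamma_k$ are at most $3M$. By (W), its column sums are at most $2M$. So the row and column sums of $g_{k+1}$ are at most $12M\ell_k\le\ell_{k+1}$. The bound on the mean occupation follows from $q_x^{k+1}\le2P_x^k$ and tameness. If $k\ge k_0$, then tameness and (H2) give $\Gamma_k(x,y)\le\one_{\{x=y\}}+6M\ell_k^{-2-\eta}$. This implies the last inequality in (H3).
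\end{proof}

\section{Long-range behavior}\label{sec:5}

\subsection{Exponential intersection tails}

We first show that every arc is sparse on all scales, as seen from every node.

\begin{lemma}\label{l:sparse}
Let $\gamma$ be an arc of level $K$, and let $k_0\le k\le K$. Then $G_k\chi_\gamma(x)\le\sigma_k^{1/2}$ for all $x\in\mV$.
\end{lemma}

\begin{proof}
Fix $x$ and call $G_k\chi_b(x)$ the \emph{load} of a subarc $b$. Let $s_j$ be the largest total load of at most two consecutive subarcs of $\gamma$ of level $j$. We have $s_k\le2\ell_k^{-\eta}\le\sigma_k$, and we must estimate $s_K$. Let $k\le j<K$.

If $\ell_k\sigma_j>1$, we use Definition~\ref{d:good}(d), which gives
\[
s_{j+1}\le8Ns_j+2t_jM_j\sigma_k\ .
\]
Since $\ell_j\ge\ell_k^{j/k}$, this case occurs only for $j<10k/\eta$.

For all larger $j$ we have $\ell_k\sigma_j\le1$, so $I_j(\chi_b,\chi_{b'})$ is at least the product of the loads of $b$ and $b'$. Consider two consecutive subarcs of level $j+1$. They are the last and the first subarc of two compatible arcs of some level at least $j+1$. By compatibility and Definition~\ref{d:good}(a), any two nonadjacent letters of their concatenation satisfy $I_j\le\sigma_j^2$. So at most two of these letters have load above $\sigma_j$, and if there are two, they are consecutive. The same holds for a single subarc. Hence
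\[
s_{j+1}\le s_j+2t_jM_j\sigma_j\ .
\]
Together, the two recursions give $s_K\le C^kt_k^C\sigma_k\le\sigma_k^{1/2}$.
\end{proof}

\begin{lemma}\label{l:exp}
There is $\delta>0$, depending only on $\Delta,d,C_d$, with the following property. If $K\ge k_0$ and $B$ is the set of nodes visited by an arc $\gamma$ of level $K$, then
\[
\sum_eq_x^K(e)\exp\Big(\delta\sum_{z\in B}\chi_e(z)\Big)\le2\qquad\hbox{for all }x\in\mV\ .
\]
\end{lemma}

\begin{proof}
Denote the exponential by $F(e)$, for arcs of any level. It is multiplicative under concatenation. Set $f_k(x):=\sum_eq_x^k(e)(F(e)-1)$ and
\[
\Theta_k:=1+\sup_xf_k(x),\qquad b_k:=\sup_xQ_kf_k(x),\qquad r_k:=\sup_x\sum_eq_x^k(e)F(e)f_k(e_+)\ .
\]
We prove by induction, for $k_0\le k\le K$, that
\begin{equation}\label{eq:ind}
\Theta_k\le\frac32\prod_{k_0\le j<k}(1+6t_j^{-2})\le2,\qquad f_k\le8^kg_k\one_B,\qquad r_k\le\sigma_k^{1/4}\ .
\end{equation}
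For $k=k_0$ this holds if $\delta$ is small, because $\|\chi_e\|_1\le\ell_{k_0}$ and by (H3). Assume \eqref{eq:ind} for some $k<K$, and write $t=t_k$, $M=M_k$. Since $\one_B\le2\chi_\gamma$, Lemma~\ref{l:sparse} gives $b_k\le2\cdot8^k\sigma_k^{1/2}$.

Consider any tame word with letters of level $k$. Let $F_i:=F(e_i)$, with $F_i:=1$ if $e_i$ does not exist, and let $Z_i:=\E[F_1\cdots F_i]$. Integrating out the last two letters, we find $Z_i-Z_{i-1}\le4r_kZ_{i-2}\le4r_kZ_{i-1}$ for $i\ge2$. Since $Z_1\le2\Theta_k$, we obtain
\begin{equation}\label{eq:Z}
Z_i\le(1+t^{-2})Z_1\le8\qquad\hbox{for }i\le2tM\ .
\end{equation}
Under $P_x^k$ we even have $Z_1\le(1+2t^{-2})\Theta_k$. By (H4), therefore, $\Theta_{k+1}\le(1+6t^{-2})\Theta_k$.

Next we use the identity
\[
F_1\cdots F_{tM}-1=\sum_{i\le tM}(F_i-1)F_{i+1}\cdots F_{tM}\ .
\]
Given its first $i$ letters, the rest of a tame word is tame, so \eqref{eq:Z} applies to it. With $q_x^{k+1}\le2P_x^k$, this gives $f_{k+1}\le32\,\Gamma_kf_k\le8^{k+1}g_{k+1}\one_B$.

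Finally, draw a word from $P_x^k$, and then a second word from $P^k_y$, where $y$ is the head of the first. Their concatenation is tame. Good words have between $4$ and $tM$ letters, so
\[
r_{k+1}\le4\sup_x\sum_{i=5}^{2tM}\E\big[F_1\cdots F_{i-1}(F_i-1)\big]\ .
\]
In the $i$-th term we substitute
\[
F_{i-2}F_{i-1}=F_{i-2}+(F_{i-1}-1)+(F_{i-2}-1)(F_{i-1}-1)\ .
\]
Integrating from the right, we bound the three resulting expectations by
\[
4b_kZ_{i-2},\qquad8\Theta_kb_kZ_{i-3},\qquad16r_k^2Z_{i-4}\ ,
\]
respectively. Hence $r_{k+1}\le CtM(b_k+r_k^2)\le8^kt^C\sigma_k^{1/2}\le\sigma_{k+1}^{1/4}$, which closes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:eit}]
Let $\varepsilon:=\delta/2$. Draw an arc from $q_x^K$ and erase the loops of its walk. This gives a simple path from $x$ to the head of the arc. The function $\chi_e$ is at least $\frac12$ on every node visited by $e$. By Lemma~\ref{l:exp}, two independent such paths therefore satisfy $\E e^{\varepsilon|\gamma\cap\gamma'|}\le2$.

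By (H2), the length of the path tends to infinity in probability as $K\to\infty$. Since $\mG$ is locally finite, the laws of all initial segments converge along a subsequence. The limits define a measure $\Pi_x$ on infinite simple paths. The bound passes to the limit for initial segments of any fixed length, and then to the whole paths by monotone convergence.
\end{proof}

\subsection{Symmetry breaking}

The next lemma is the argument of Garban and Spencer~\cite{GS}. It combines the estimator of~\cite{AMMSS} with a correlation inequality from~\cite{MMP}. We give the proof in the form that we need.

\begin{lemma}\label{l:gs}
Let $\Pi$ be a law on infinite simple paths from $x$. Assume that the number $X$ of common edges of two independent samples satisfies $\E e^{\varepsilon X}\le2$. Then ${\rm mag}_\beta(x)\ge1-C_\varepsilon/\beta$ for $\beta\ge C_\varepsilon$, where $C_\varepsilon$ depends only on $\varepsilon$.
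\end{lemma}

\begin{proof}
Fix $\Lambda\ni x$ and orient the edges that meet $\Lambda$. For phases $\psi=(\psi_e)$, let $\langle\cdot\rangle^\psi$ be defined as in \eqref{eq:xy}, with $\cos(\nabla\theta(e)-\psi_e)$ in place of $\cos\nabla\theta(e)$. We claim that
\begin{equation}\label{eq:mmp}
|\langle e^{i\theta_x}\rangle^\psi|\le\langle\cos\theta_x\rangle_{\Lambda,\beta}\ .
\end{equation}
For real $s$, write $\langle\cos\theta_x\rangle^0-\langle\cos(\theta_x-s)\rangle^\psi$ as a double integral over $\theta$ and $\theta'$. The substitution $\theta=\phi-\phi'$, $\theta'=\phi+\phi'$ preserves Haar measure. Up to a positive factor, it turns the integrand into
\[
\sin(\phi_x-\tfrac s2)\sin(\phi'_x-\tfrac s2)\exp\Big(2\beta\sum_e\cos\big(\nabla\phi(e)-\tfrac{\psi_e}2\big)\cos\big(\nabla\phi'(e)-\tfrac{\psi_e}2\big)\Big)\ .
\]
After expanding the exponential, the integral becomes a sum of squares with nonnegative coefficients. This proves \eqref{eq:mmp}.

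Now let $\theta$ consist of independent uniform angles on $\Lambda$, and let it vanish elsewhere. Let $\zeta_e$ be independent angles with density proportional to $e^{\beta\cos\zeta}$, and put $\psi:=\nabla\theta+\zeta$. By Bayes' formula, the conditional law of $\theta$ given $\psi$ is $\langle\cdot\rangle^\psi$. The number $\varrho:=\E e^{\pm i\zeta_e}$ satisfies $1-C/\beta\le\varrho<1$, and it is positive. Stop each path when it first leaves $\Lambda$, and define
\[
Y:=\int\varrho^{-|\gamma|}\exp\Big(i\sum_{e\in\gamma}\pm\psi_e\Big)\,d\Pi(\gamma)\ .
\]
Here $|\gamma|$ is the number of edges of $\gamma$, and the sign records the direction in which $e$ is traversed. The gradients in the sum add up to $-\theta_x$. Hence $\E[e^{i\theta_x}Y]=1$ and $\E|Y|^2\le\E\varrho^{-2X}$. Since $Y$ is a function of $\psi$, \eqref{eq:mmp} yields
\[
1=\E\big[\langle e^{i\theta_x}\rangle^\psi\,Y\big]\le\langle\cos\theta_x\rangle_{\Lambda,\beta}\big(\E\varrho^{-2X}\big)^{1/2}\ .
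\]
If $\beta$ is so large that $2\log(1/\varrho)\le\varepsilon$, Jensen's inequality gives
\[
\langle\cos\theta_x\rangle_{\Lambda,\beta}\ge2^{-\log(1/\varrho)/\varepsilon}\ge1-C_\varepsilon/\beta\ .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:xy}]
Apply Lemma~\ref{l:gs} to the measures $\Pi_x$ of Theorem~\ref{t:eit}.
\end{proof}

\subsection{Quasi-transitive graphs}

\begin{proof}[Proof of Theorem~\ref{t:trans}]
We use the following known dichotomy, which rests on theorems of Gromov, Trofimov, and Coulhon and Saloff-Coste; see~\cite[Section~5]{Woe}. A connected, locally finite, quasi-transitive graph either has at most quadratic growth and is recurrent, or has at least cubic growth and satisfies $({\rm IS}_3)$. Hence (a) implies (b) by Theorem~\ref{t:eit}.

If (b) holds, then the assumption of Lemma~\ref{l:gs} is satisfied for small $\varepsilon$, and (c) follows.

That (c) implies (a) is known~\cite{MW}. We recall the argument of~\cite{McS}. For real $h$ supported in $\Lambda$, the contour shift $\theta\mapsto\theta+ih$ gives
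\[
\langle\cos\theta_x\rangle_{\Lambda,\beta}\le\exp\Big(-h(x)+\beta\sum_{yz\in\mE}\big(\cosh(h(y)-h(z))-1\big)\Big)\ .
\]
If $\mG$ is recurrent, there are finitely supported functions $h$ with $\sum_{yz}(h(y)-h(z))^2\le1$ and $h(x)$ arbitrarily large. So (c) fails.
\end{proof}

\begin{rem}
The passage from paths to magnetization depends on \eqref{eq:mmp}, whose proof is specific to spins on the circle. We make no claim about ferromagnets with three or more spin components. We also leave open the case of isoperimetric profiles that exceed $|A|^{1/2}$ by less than a power of $|A|$.
\end{rem}

\end{document}
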